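\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}
\newcommand{\ze}{\zeta}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\x}{\times}
\newcommand{\del}{\partial}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Tight contact structures and pseudo-Anosov flows}
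\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\om$ be a closed $2$--form which is positive on a contact structure
$\xi=\ker\al$ on a closed $3$--manifold $Y$. We prove that $\om+t\,d\al$
has a contractible closed characteristic for almost every small $t$
under either of the following assumptions: (i) $Y$ is not aspherical,
for instance because it has a metric with positive scalar curvature,
or (ii) $\xi$ is not universally tight. This gives a criterion for
tightness which needs neither a symplectic filling nor a Reeb flow. As
an application we show that every contact structure transverse to a
transitive pseudo-Anosov flow is universally tight. This covers all
pseudo-Anosov flows on hyperbolic $3$--manifolds, including
$L$--spaces. The same conclusion holds for nonwandering quasigeodesic
flows on hyperbolic $3$--manifolds.
\end{abstract}

\subjclass[2020]{Primary 57K33; Secondary 37D20, 53D35}
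\keywords{Tight contact structures, pseudo-Anosov flows, closed
characteristics, positive scalar curvature, symplectic fillings}

\maketitle

\section{Introduction}\label{s:intro}

\subsection{Basic facts and questions on tightness}\label{ss:facts}

Throughout the paper $Y$ is a closed, connected, oriented
$3$--manifold. Contact structures are cooriented and positive; results
about negative ones follow by reversing the orientation of $Y$. A
contact structure is {\sl universally tight} if its lift to the
universal cover is tight. A closed $2$--form $\om$ {\sl dominates}
$\xi=\ker\al$ if $\al\wedge\om>0$.

Lisca~\cite{Li} found the first oriented $3$--manifold without
symplectically fillable contact structures, and Etnyre and
Honda~\cite{EH} showed that it has no tight ones either. The existence
problem for tight structures has since been solved for Seifert fibered
and for irreducible toroidal manifolds (see~\cite{LS} and the references
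there). What is left is the following:

\begin{quest}\label{q:exist}
Does every hyperbolic $3$--manifold carry a tight contact structure?
\end{quest}

One difficulty is that there are few ways to prove that a given
structure is tight. Two of the main ones start from a volume preserving
flow transverse to $\xi$ or, what amounts to the same, from a dominating
form $\om$, whose kernel directs the flow.

The first is due to Eliashberg and Thurston~\cite{ET}. If the flow is
also transverse to a negative contact structure, such as a perturbation
of a taut foliation, then $[0,1]\x Y$ is a symplectic semi-filling of
$(Y,\xi)$, and $\xi$ is tight by the theorem of Eliashberg and
Gromov~\cite{El1,Gr}. This semi-filling has disconnected boundary. By the
main theorem of~\cite{Li} no such object exists when $Y$ has a metric
with positive scalar curvature, and Ozsv\'ath and Szab\'o~\cite{OS}
extended the obstruction to all $L$--spaces. Many hyperbolic manifolds
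are therefore out of reach of this method.

The second is due to Hofer~\cite{Ho}: if the flow is a Reeb flow of $\xi$
and has no contractible periodic orbits, then $\xi$ is universally
tight. Here no filling is needed, but one must have $\om=d\al$, which is
much more restrictive than transversality. Bae, Wiegand and
Zehmisch~\cite{BWZ} treated the case in which this equation holds on a
covering space, with suitable bounds.

The flows which come naturally with a hyperbolic $3$--manifold are the
pseudo-Anosov ones. They exist on infinitely many hyperbolic
$L$--spaces, for example on all large surgeries along the $(-2,3,7)$
pretzel knot. Massoni and Zung~\cite{MZ} have recently shown that the
contact structures transverse to a flow govern the foliations transverse
to it. Roughly speaking, a transverse foliation exists exactly when there
are transverse contact structures of both signs. It is then natural to
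ask what a single sign is worth.

\begin{quest}\label{q:flow}
Must a contact structure transverse to a pseudo-Anosov flow be tight?
\end{quest}

The analogous question for Seifert fibrations has a positive answer
(cf~\cite{ET,Gi}), because a contact structure transverse to compact
fibers is a complete connection. That argument is not available for
pseudo-Anosov flows. For flows with a positive Birkhoff section, the work
of Colin and Honda~\cite{CH} and of Zung~\cite{Zu} provides one associated
tight contact structure, by turning a modification of the flow into a
Reeb flow.

\subsection{Statement of results}\label{ss:results}

We do not settle question~\ref{q:exist}. We prove a criterion for
tightness which dispenses with both the second contact structure and the
Reeb condition, and which answers question~\ref{q:flow} on every
hyperbolic manifold.

Fix a Riemannian metric on $Y$, and let $V$ be a continuous, nowhere
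vanishing vector field. An {\sl $\ep$--orbit} of $V$ is a piecewise $C^1$
path $\ga$ with $|\dot\ga-V(\ga)|<\ep$. We call $V$ {\sl recurrent} if,
for every $\ep>0$, every point of $Y$ lies on a closed $\ep$--orbit. We
call $V$ {\sl essential} if, for some $\ep>0$, no closed $\ep$--orbit is
contractible. Neither notion depends on the metric.

\begin{thm}\label{t:tight}
Let $\xi$ be a contact structure on $Y$ which is transverse to a
recurrent, essential vector field. Then $Y$ is aspherical and $\xi$ is
universally tight.
\end{thm}

By a {\sl flow} we shall mean the flow of a continuous, nowhere
vanishing, uniquely integrable (eg Lipschitz) vector field, and
transversality refers to this vector field. The generator of a
nonwandering flow is recurrent, since a long orbit segment with both ends
near a given point can be closed up through that point by a $C^1$--small
change. This applies to transitive flows and to volume preserving ones.

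\begin{cor}\label{c:pA}
Every contact structure transverse to a transitive pseudo-Anosov flow is
universally tight. If $Y$ is hyperbolic, this holds for every
pseudo-Anosov flow on $Y$.
\end{cor}

\begin{proof}
The generator of a pseudo-Anosov flow is essential by
proposition~\ref{p:essential} below, so theorem~\ref{t:tight} gives the
first assertion. Pseudo-Anosov flows on atoroidal manifolds are
transitive by a result of Mosher~\cite{Mo}.
\end{proof}

A flow on a hyperbolic manifold is {\sl quasigeodesic} if its orbits lift
to quasigeodesics in $\mathbb H^3$, with constants independent of the
orbit (by~\cite{Ca} the uniformity is automatic on a closed manifold).

\begin{cor}\label{c:qg}
Every contact structure transverse to a nonwandering quasigeodesic flow
on a closed hyperbolic $3$--manifold is universally tight.
\end{cor}

\begin{proof}
Fix $L>0$. If $\ep$ is small, then on each time interval of length $L$ a
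lifted $\ep$--orbit stays within distance $1$ of a true orbit. Hence it
is an $L$--local quasigeodesic, with constants which do not depend on
$L$. When $L$ is large such a path is a global quasigeodesic
(\cite{CDP}, chapter~3), so it cannot be periodic. Thus the generator is
essential, and theorem~\ref{t:tight} applies.
\end{proof}

Combining the two corollaries with~\cite{CGH}, we see that on a closed
hyperbolic $3$--manifold only finitely many isotopy classes of contact
structures have a representative transverse to a flow of either kind.

Theorem~\ref{t:tight} will be deduced from an existence result for
periodic orbits. Given a contact form $\al$ and a closed $2$--form $\om$,
put
\[
\om_t=\om+t\,d\al .
\]
The values of $t$ for which $\om_t$ dominates $\ker\al$ form a half-line
$(t_*,+\infty)$, and $t_*<0$ exactly when $\om$ itself dominates. For
$t>t_*$ let $R_t$ be the vector field defined by
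$\iota_{R_t}\om_t=0$ and $\al(R_t)=1$. Its periodic orbits are the
{\sl closed characteristics} of $\om_t$; we allow them to be multiply
covered.

\begin{thm}\label{t:orbits}
Let $\xi=\ker\al$ be a contact structure and $\om$ a closed $2$--form on
$Y$. Suppose that one of the following holds:
\begin{enumerate}
\item[\rm(i)] $Y$ is not aspherical,
\item[\rm(ii)] $\xi$ is not universally tight.
\end{enumerate}
Then $R_t$ has a contractible periodic orbit for almost every $t>t_*$.
\end{thm}

When $\om=d\al$ every $R_t$ is the Reeb field, and we recover the main
results of~\cite{Ho}. Assumption (i) holds whenever $Y$ has a metric with
positive scalar curvature~\cite{GL}. For such $Y$, the theorem
of~\cite{Li} says that a symplectic manifold lying under a convex copy of
$Y$ cannot be completed compactly with a second convex boundary
component. Theorem~\ref{t:orbits} says that already the thinnest collar
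under $Y$ contains contractible closed characteristics.

\begin{rem}\label{r:sharp}
Neither assumption on the vector field can be removed from
theorem~\ref{t:tight}. A Reeb field of an overtwisted structure is
transverse and recurrent. For the other assumption start on $T^3$ with
$\xi=\ker(dz+\cos z\,dx-\sin z\,dy)$ and $V=\del_z$. Around an orbit of
$V$ choose coordinates $(s,r,\theta)$ in which
$\xi=\ker(ds+r^2d\theta)$. By a convex interpolation we may arrange that
$V=\del_s$ on a thin tube, keeping $V$ transverse to $\xi$ and
$dz(V)>0$. A full Lutz twist in a shell $r_0\le r\le r_1$ of this tube
gives an overtwisted form $h_1(r)ds+h_2(r)d\theta$. Let $f(r)\ge0$ be a
small bump function, positive on the shell and zero near $r=0$. Adding
$Nf(r)dr$ to the form affects neither the contact condition nor, by
Gray's theorem, the isotopy class. For large $N$ the resulting structure
is transverse to $V+f\del_r$. This vector field is essential, because
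$dz$ is positive on it.
\end{rem}

Theorem~\ref{t:orbits} says nothing about an individual value of $t$.
We expect the exceptional set to be empty:

\begin{conj}\label{conj:all}
Under the assumptions of theorem~\ref{t:orbits}, $R_t$ has a contractible
periodic orbit for every $t>t_*$.
\end{conj}

The paper is organized as follows. In section~\ref{s:prelim} we extract
from the classical arguments with holomorphic curves the statement that
we need, and we recall some facts about flows. In section~\ref{s:main} we
prove theorems~\ref{t:orbits} and~\ref{t:tight}, and we show that
pseudo-Anosov flows are essential. The idea is that, with no filling to
contain them, the classical families of curves must cross a whole collar
of $Y$ while keeping bounded area. When the collar is made very long,
some slice of such a curve is nearly a closed characteristic. The
principle that curves crossing a collar yield closed characteristics goes
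back to Hofer and Viterbo~\cite{HV}, and the passage to almost every
level by differentiation to Struwe~\cite{St}. Stretching along
hypersurfaces which are not stable was developed by Fish and
Hofer~\cite{FH}, and the stretching of a whole collar is close to the
adiabatic neck stretching of Prasad~\cite{Pr}. We shall not need their
compactness theories, since we take limits of slices only.

\section{Preliminaries}\label{s:prelim}

Let $\xi=\ker\al$ and $\om$ be as in theorem~\ref{t:orbits}, and fix
numbers $t_*<t_-<t_0<t_1$. On the collar $C=[t_-,t_1]\x Y$ consider the
closed form
\[
\Om=\om+d(t\al)=\om_t+dt\wedge\al .
\]
It is symplectic, because $\Om^2=2\,dt\wedge\al\wedge\om_t$. We call an
almost complex structure $J$ on $C$ {\sl admissible} if it is tamed by
$\Om$ and preserves the plane field $\xi$ on each level $\{t\}\x Y$. The
Levi form of a level is then a positive multiple of
$d\al(\cdot,J\cdot)|_\xi$, so every level is strictly $J$--convex. In
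particular, $t$ has no interior maximum on a non-constant
$J$--holomorphic curve.

The next proposition is what the arguments of Gromov, Eliashberg, McDuff
and Hofer~\cite{Gr,El1,Mc,Ho} give when they are applied to a collar in
place of a filling. Since it is not usually stated in this form, we
indicate how it follows from their standard ingredients.

\begin{prop}\label{p:cross}
Suppose that either {\rm(a)} $\xi$ is overtwisted, or {\rm(b)} $\xi$ is
tight and $\pi_2(Y)\ne0$, or {\rm(c)} $\xi$ is tight and $Y=S^3$. Then
there are a compact symplectic manifold $(W,\Om)$, obtained from $C$ by
attaching a piece along $\{t_1\}\x Y$, and a constant $A$ with the
following property. Every admissible $J$ has a tame extension to $W$ for
which there is a $J$--holomorphic map $u\colon\Si\to W$, with $\Si$ a
disc or a sphere, such that:
\begin{enumerate}
\item[(1)] $\int_\Si u^*\Om\le A$,
\item[(2)] $u(\Si)$ meets both $\{t_0\}\x Y$ and $\{t_1\}\x Y$, while
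$u(\del\Si)\cap C=\emptyset$,
\item[(3)] $u$ maps every loop in $u^{-1}(C)$ to a loop contractible in
$C$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (a) let $F\subset Y$ be an overtwisted disc whose characteristic
foliation is radial, and singular exactly at an elliptic point $e$ and
along $\del F$. In case (b) let $F$ be an embedded, homotopically
non-trivial sphere. Since $\xi$ is tight, we may assume that all the
characteristic leaves of $F$ run between two elliptic points $e$ and
$e'$~\cite{El2}. Choose a $1$--form $\beta$ on $Y$ with $d\beta=\om$ near
$F$ in case (a), near $e$ and $e'$ in case (b), and everywhere in case
(c). Extend $\Om$ to $[t_1,+\infty)\x Y$ as
$\om-d(\chi(t)\beta)+d(t\al)$, where $\chi$ increases from $0$ to $1$.
The square of this form is
\[
2\,dt\wedge(\al-\chi'\beta)\wedge(\om-\chi\,d\beta+t\,d\al),
\]
which is positive if $\chi'$ is small and supported where $t$ is large.
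Where $\chi=1$ and $d\beta=\om$, the form is that of the symplectization
of $\xi$. We cut the half-cylinder along the graph of a large function on
$Y$, and identify the new boundary component with $Y$. The function can
be chosen so that the induced contact form is standard near the singular
set of $F$ in cases (a) and (b), and is that of a round sphere in case
(c); for the latter we use the uniqueness of the tight structure on
$S^3$~\cite{El2}.

In cases (a) and (b) let $W$ be the manifold just obtained. It retracts
onto $C$, so (3) holds for every disc. Extend $J$ so that it preserves
$\xi$ along the upper boundary, and so that it agrees with the usual
integrable models near the singular set of $F$. We use the following
facts about non-constant $J$--holomorphic discs with boundary on $F$
(see~\cite{El1,Ho}, and~\cite{Ni,MNW} for this choice of models). They
depend only on the local models and on the convexity of the upper
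boundary.
\begin{itemize}
\item From each elliptic point emanates a one-parameter family of regular
discs of Maslov index $2$, the Bishop family. A simple disc which comes
close enough to the elliptic point belongs to this family.
\item The interior of a disc is disjoint from the upper boundary. Its
boundary is transverse to the characteristic foliation, and all
boundaries cross the leaves in the same direction.
\item In case (a) no disc enters a certain neighborhood of $\del F$.
\end{itemize}
Every non-constant holomorphic sphere in the interior of $W$ meets
$W\setminus C$, and none is contained in the model neighborhoods. So we
may choose the extension generically, in such a way that all simple
spheres and all discs with embedded boundary on $F$ are regular. Then
simple spheres have $c_1\ge1$, and discs with embedded boundary have
positive Maslov index.

Let $\cM$ be the component of the moduli space of unparametrized discs in
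$W\setminus(\{t_-\}\x Y)$ which contains the Bishop family of $e$. It is a
$1$--manifold. The boundary of a disc $u\in\cM$ crosses each
characteristic leaf once. Thus it bounds a disc in $F$ containing $e$, to
which $u$ is homotopic relative to the boundary. Hence (1) holds with
$A=\int_F|\Om|$, a constant independent of $J$.

Suppose that no disc of $\cM$ meets $\{t_0\}\x Y$. Then all of them lie
in the compact set $\{t\ge t_0\}$, and Gromov's compactness theorem
applies. Consider a sequence in $\cM$ which stays away from the elliptic
points. Since the boundaries cross each leaf once, its limit has exactly
one non-constant disc component, and this component has embedded
boundary. Since the total Maslov index is $2$, there are no sphere
components. Therefore $\cM$ becomes a compact interval after adding
elliptic points at its ends, each elliptic point accounting for at most
one end. In case (a) this is impossible. In case (b) the interval joins
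$e$ to $e'$, and its discs define a map from the $3$--ball to $W$ whose
restriction to the boundary has degree $\pm1$ onto $F$. This contradicts
the choice of $F$. So some disc of $\cM$ satisfies (2).

In case (c) glue to the round sphere the complement of a ball in a
suitably scaled $\mathbb{CP}^2$, and call the result $W$. Property (3) is
trivial. The group $H_2(W;\Z)$ is generated by the line at infinity $H$.
Extend $J$ so that $H$ is holomorphic, fix $p\in H$, and put
$A=\int_H\Om$. The holomorphic spheres in the class $[H]$ are embedded
and regular, and those through $p$ which lie in the interior of $W$
foliate an open subset of $W\setminus\{p\}$~\cite{Gr,Mc}. No bubbling is
possible in this class. If none of these spheres met $\{t_0\}\x Y$, they
would form a compact family. The open subset would then be closed, hence
all of $W\setminus\{p\}$, which is absurd.
\end{proof}

We now turn to vector fields. For $0<\ep<\min|V|$ and $x\in Y$, let
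$\Lambda_\ep(x)\subset T_xY$ be the set of positive multiples of the
vectors $w$ with $|w-V(x)|<\ep$. It is an open convex cone which does not
contain $0$. The following lemma is a well-known observation of
Sullivan~\cite{Su}.

\begin{lem}\label{l:sullivan}
Let $V$ be recurrent, and let $\vol$ be a volume form on $Y$. Then there
is a smooth vector field $X$ with values in $\Lambda_\ep$ such that
$\iota_X\vol$ is closed.
\end{lem}

\begin{proof}
After rounding corners and perturbing a closed $\ep/2$--orbit, we find
through each $x\in Y$ a smooth embedded closed curve tangent to
$\Lambda_\ep$. It has a tubular neighborhood $S^1\x D^2$ in which all the
circles $S^1\x\{\text{pt}\}$ are tangent to $\Lambda_\ep$. Pulling back a
bump $2$--form from $D^2$ we obtain a closed form $\iota_{X_x}\vol$,
where $X_x$ takes values in $\Lambda_\ep\cup\{0\}$ and $X_x(x)\ne0$. By
compactness and convexity, a finite sum of such fields takes values in
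$\Lambda_\ep$.
\end{proof}

Finally we recall the structure of a pseudo-Anosov flow, referring
to~\cite{FM,BM} for details. Let $\phi_t$ be the lifted flow on the
universal cover $\widetilde Y$. Its orbit space $\cO$ is a plane; let
$q\colon\widetilde Y\to\cO$ be the projection. The weak stable and
unstable foliations project to transverse singular foliations of $\cO$,
with countably many singular leaves. A {\sl polygon} is a compact disc
$P\subset\cO$ which, with its two foliations, is a standard neighborhood
of a point with $p\ge2$ prongs, the {\sl center} of $P$. It has $2p$
sides, alternately stable and unstable, and we require the stable sides
to lie in regular leaves. A {\sl box} is a compact set
$B\subset\widetilde Y$ obtained by lifting a polygon $P=q(B)$ to a
section of the flow and flowing it for a short time. Every point lies in
the interior of a box. We shall use three standard facts.
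\begin{enumerate}
\item[(F1)] A regular stable leaf is a properly embedded line in $\cO$,
and it meets a polygon in at most one arc.
\item[(F2)] If $q(x)$ and $q(y)$ lie on the same stable leaf, there is an
increasing homeomorphism $\sigma$ of $\R$ such that
$d(\phi_t(x),\phi_{\sigma(t)}(y))\to0$ as $t\to+\infty$.
\item[(F3)] Let $B$ be a box, $x\in B$, and let $o$ be joined to $q(x)$ by
an unstable segment in $q(B)$. Then the distance from $\phi_{-t}(x)$ to
the orbit $q^{-1}(o)$ tends to $0$ as $t\to+\infty$, uniformly in $x$ and
$o$.
\end{enumerate}

\section{Proofs of the main results}\label{s:main}

We begin by assuming that $(Y,\xi)$ satisfies one of the hypotheses of
proposition~\ref{p:cross}, whose notation we keep. The general case will
be reduced to this one by passing to a finite cover.

Fix a complex structure $j$ on $\xi$ compatible with its orientation.
Along $\{t\}\x Y$ the tangent bundle of $C$ splits as
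$\langle\del_t,R_t\rangle\oplus\xi$, and we write $v=v'+v''$ accordingly.
For a positive integer $n$ introduce the stretched coordinate $a=nt$, and
define an almost complex structure $J_n$ on $C$ by
\[
J_n\del_a=R_t,\qquad J_n|_\xi=j .
\]
Let $g_n$ be the metric for which $\del_a$ and $R_t$ are orthonormal and
orthogonal to $\xi$, and which equals $\om_t(\cdot,j\cdot)$ on $\xi$. It
is invariant under $J_n$. Consider on $C$ the $2$--forms
$\nu=da\wedge\al$ and $\eta=\om+t\,d\al$, so that
\begin{equation}\label{e:split}
\Om=\tfrac1n\,\nu+\eta .
\end{equation}
The form $\eta$ has kernel $\langle\del_a,R_t\rangle$, and $d\al$
restricts to zero on this plane. Hence, with norms taken in $g_n$,
\begin{equation}\label{e:point}
\begin{gathered}
\nu(v,J_nv)=|v'|^2,\qquad \eta(v,J_nv)=|v''|^2,\\
|d\al(v,J_nv)|\le c_0\bigl(|v'|\,|v''|+|v''|^2\bigr),
\end{gathered}
\end{equation}
where $c_0$ does not depend on $n$. In particular $J_n$ is admissible.
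On a $J_n$--holomorphic curve both $\nu$ and $\eta$ are non-negative, and
their sum is the area form of $g_n$.

Let $u_n\colon\Si_n\to W$ be the curve given by proposition~\ref{p:cross}
for $J_n$. Define a positive measure on $I=[t_0,t_1]$ by
\[
\mu_n(Z)=\int_{u_n^{-1}(Z\x Y)}u_n^*\Om .
\]
Its total mass is at most $A$. After passing to a subsequence, $\mu_n$
converges weakly to a finite measure $\mu$.

We shall find periodic orbits as limits of approximate ones, by means of
an elementary lemma. In it, norms refer to the fixed metric on $Y$.

\begin{lem}\label{l:limit}
Let $\ga_k\colon\R/T_k\Z\to Y$ be smooth contractible loops and let
$\tau_k\in I$. Suppose that $\tau_k\to\tau$, that
$\limsup T_k\le T<\infty$, and that
\[
\de_k^2:=\frac1{T_k}\int_0^{T_k}|\dot\ga_k-R_{\tau_k}(\ga_k)|^2
\longrightarrow0 .
\]
Then $R_\tau$ has a contractible periodic orbit of period at most $T$.
\end{lem}

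\begin{proof}
Passing to a subsequence, assume that $T_k\to T'\le T$ and
$\ga_k(0)\to x$. The length of $\ga_k$ is at most a constant times $T_k$.
Choose a function $f$ near $x$ with $df(R_\tau)>2$. If $T'=0$, then for
large $k$ the loop $\ga_k$ lies in a small neighborhood of $x$, and
\[
0=\int_0^{T_k}df(\dot\ga_k)\ge T_k\bigl(1-\de_k\sup|df|\bigr)>0,
\]
which is absurd. So $T'>0$. The derivatives $\dot\ga_k$ are bounded in
$L^2$, so after rescaling the domains a subsequence converges uniformly
to a loop $\ga\colon\R/T'\Z\to Y$. Since
$\int|\dot\ga_k-R_{\tau_k}(\ga_k)|\le\de_kT_k\to0$, the limit satisfies
the integral form of the equation $\dot\ga=R_\tau(\ga)$. A uniform limit
of contractible loops is contractible.
\end{proof}

\begin{lem}\label{l:slice}
Let $I'\subset I$ be a closed interval of length $b>0$, and let
$E>\mu(I')$. Then for some $\tau\in I'$ the field $R_\tau$ has a
contractible periodic orbit of period at most $E/b$.
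\end{lem}

\begin{proof}
Since $I'$ is closed, $\mu_n(I')\le E$ for large $n$. The interval $nI'$
contains $N=\lfloor nb\rfloor$ disjoint open intervals of length $1$.
By~\eqref{e:split} one of them, say $K$, has the following property: if
$P_n$ and $Q_n$ denote the integrals of $u_n^*\nu$ and $u_n^*\eta$ over
$(a\circ u_n)^{-1}(K)$, then $P_n/n+Q_n\le E/N$. Consequently
\begin{equation}\label{e:upper}
\limsup P_n\le E/b,\qquad Q_n\to0 .
\end{equation}

On the other hand, there is a constant $c_1>0$, independent of $n$, such
that
\begin{equation}\label{e:lower}
P_n+Q_n\ge c_1 .
\end{equation}
Indeed, $P_n+Q_n$ is the $g_n$--area of the part of $u_n$ lying in the
slab $\{a\in K\}$. By property (2) the curve has no boundary in the slab,
and it passes through its middle level. After translating $K$ to $(0,1)$,
the pair $(J_n,g_n)$ on the slab is built from $R_t$ and $\om_t$ with
$t=t'+a/n$, for some $t'\in I$. It depends smoothly on the parameters
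$(t',1/n)$, which range in a compact set. So~\eqref{e:lower} follows from
the monotonicity lemma for holomorphic curves (\cite{Gr}; \cite{Hu},
chapter~II), applied with uniform constants to a small ball centered at a
point of the curve on the middle level.

Let $s\in K$ be a regular value of $a\circ u_n$. Its preimage $\Ga_s$ is a
finite union of circles in the interior of $\Si_n$. If $v$ is the image
under $du_n$ of a non-zero vector tangent to $\Ga_s$, then $da(v)=0$ and
$\al(v)=-da(J_nv)\ne0$. We can therefore parametrize each circle so that
its image $\ga$ in $Y$ satisfies
\[
\dot\ga=R_{s/n}+\ze,\qquad \ze\in\xi .
\]
Let $\ell(s)=\int_{\Ga_s}u_n^*\al$ be the sum of the periods of these
loops, and let $h(s)$ be the sum of the integrals of $|\ze|^2$ along
them. By~\eqref{e:point}, $u_n^*\eta=|\ze|^2\,u_n^*\nu$ at the regular
points of $a\circ u_n$, while $u_n^*\nu$ vanishes at the critical points.
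The coarea formula gives
\begin{equation}\label{e:coarea}
\int_K\ell(s)\,ds=P_n,\qquad\int_Kh(s)\,ds\le Q_n .
\end{equation}
For regular values $s<s'$ in $K$, the oriented boundary of
$(a\circ u_n)^{-1}[s,s']$ is $\Ga_{s'}-\Ga_s$. Stokes' theorem,
\eqref{e:point} and the Cauchy--Schwarz inequality give
\[
|\ell(s')-\ell(s)|\le\kappa_n:=c_0\bigl(\sqrt{P_nQ_n}+Q_n\bigr),
\]
and $\kappa_n\to0$ by~\eqref{e:upper}. Since $K$ has length $1$, it
follows from~\eqref{e:coarea} and~\eqref{e:lower} that
\[
c_1-Q_n-\kappa_n\le\ell(s)\le P_n+\kappa_n
\]
for every regular value $s\in K$.

By~\eqref{e:coarea} we may choose a regular value $s_n$ with
$h(s_n)\le Q_n$. Among the loops of $\Ga_{s_n}$ there is one, say
$\ga_n$, with period $T_n\le P_n+\kappa_n$, on which the mean value of
$|\ze|^2$ is at most
\[
\frac{h(s_n)}{\ell(s_n)}\le\frac{Q_n}{c_1-Q_n-\kappa_n}\longrightarrow0 .
\]
The restrictions of the metrics $g_n$ to $\xi$ are uniformly comparable
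with the fixed metric, and $\ga_n$ is contractible in $Y$ by property
(3). Passing to a subsequence along which $s_n/n$ converges to some
$\tau\in I'$, we conclude by lemma~\ref{l:limit} and~\eqref{e:upper}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t:orbits}]
Suppose first that proposition~\ref{p:cross} applies. By Lebesgue's
differentiation theorem, for almost every $t$ in the interior of $I$ there
is a finite $T$ such that $\mu([t-\de,t+\de])<2\de T$ for all small
$\de>0$. By lemma~\ref{l:slice} there is then a sequence $\tau_k\to t$
such that $R_{\tau_k}$ has a contractible periodic orbit of period at
most $T$. By lemma~\ref{l:limit}, so does $R_t$. Since $I$ is an arbitrary
compact interval in $(t_*,+\infty)$, the theorem holds in this case.

In general it is enough to prove the conclusion for a finite cover of
$Y$, because contractible periodic orbits project to contractible
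periodic orbits. Under assumption (i), either $\pi_2(Y)\ne0$ or $\pi_1(Y)$
is finite. In the first case $(Y,\xi)$ satisfies (a) or (b). In the
second the universal cover is $S^3$ by Perelman's theorem
(see~\cite{MT}), and it satisfies (a) or (c). Under assumption (ii) there
is an overtwisted disc $D\subset\widetilde Y$. Only finitely many
non-trivial $g\in\pi_1(Y)$ have $gD\cap D\ne\emptyset$. By~\cite{He} and
geometrization $\pi_1(Y)$ is residually finite, so some subgroup of finite
index contains none of them. The disc $D$ embeds in the corresponding
cover, which therefore satisfies (a).
\end{proof}

\begin{proof}[Proof of theorem~\ref{t:tight}]
Let $V$ be the vector field, and choose a contact form $\al$ for $\xi$
with $\al(V)>0$. Take $\ep$ so small that $\al$ is positive on
$\Lambda_\ep$ and no closed $\ep$--orbit of $V$ is contractible. Let $X$
be given by lemma~\ref{l:sullivan} for a positive volume form, and put
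$\om=\iota_X\vol$. Then $\al\wedge\om=\al(X)\vol>0$, so $t_*<0$, and
$R_0=X/\al(X)$ takes values in $\Lambda_\ep$. The same is true of $R_t$
for all $t$ near $0$. For such $t$, the orthogonal projection of $V$ to
the line spanned by $R_t$ is a positive multiple of $R_t$, and it lies
within distance $\ep$ of $V$. Thus every periodic orbit of $R_t$ can be
reparametrized as a closed $\ep$--orbit of $V$, and is not contractible.
Since this holds for a whole interval of values of $t$, both assumptions
of theorem~\ref{t:orbits} must fail.
\end{proof}

It remains to prove the fact used in corollary~\ref{c:pA}. For Anosov
flows it is a consequence of the shadowing lemma. Near a singular orbit,
however, an $\ep$--orbit may arrive along a stable prong and leave along
an unstable prong which is not adjacent to it, and then no true orbit
follows it. We use a separation argument instead.

\begin{prop}\label{p:essential}
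The generator of a pseudo-Anosov flow on $Y$ is essential.
\end{prop}

\begin{proof}
Choose a $\pi_1(Y)$--invariant family of boxes $B\subset\widetilde Y$,
finite modulo $\pi_1(Y)$, together with an equivariant choice of compact
sets $B'\subset\Int B$ whose interiors cover $\widetilde Y$. There is
$\rho>0$ such that $\Int B$ always contains the $\rho$--neighborhood of
$B'$. By (F1), the leaf through a stable side of the polygon $q(B)$ bounds
an open half-plane of $\cO$ containing $\Int q(B)$. Let $\cH(B)$ be the
finite set of these half-planes. We claim the following:

\smallskip
\noindent$(*)$\quad{\sl Given $x\in B'$ and $H\in\cH(B)$, there are
$t\ge1$, a box $B_1$ of the family and $H_1\in\cH(B_1)$ such that
$\phi_t(x)\in\Int B_1'$ and $\overline{H_1}\subset H$.}
\smallskip

Put $P=q(B)$ and $o=q(x)\in\Int P$, and let $S$ be the side of $P$
contained in the leaf $\del H$. We define a point $o'$ on the stable leaf
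of $o$, and a short unstable segment $\lambda\subset\Int P$ starting at
$o'$. If $o$ does not lie on a stable prong of the center of $P$, then the
stable arc through $o$ cuts $P$ in two; we take $o'=o$ and let $\lambda$
point into the part containing $S$. Otherwise we let $o'$ be the center,
and take $\lambda$ along the unstable prong which ends on $S$. In both
cases every stable arc of $P$ through $\lambda\setminus\{o'\}$ separates
$o$ from $S$ in $P$. By (F1) it follows that
\begin{equation}\label{e:separate}
\text{every regular stable leaf meeting $\lambda\setminus\{o'\}$
separates $o$ from $\del H$.}
\end{equation}

Fix $y\in q^{-1}(o')$, and let $o''$ be the other endpoint of $\lambda$.
Let $t$ be large, and choose $B_1$ with $\phi_t(x)\in\Int B_1'$. By (F2)
we have $\phi_{\sigma(t)}(y)\in\Int B_1$, where $\sigma(t)$ is also large.
Thus both $o$ and $o'$ lie in the interior of $P_1=q(B_1)$. The segment
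$\lambda$ cannot be contained in $P_1$. Otherwise (F3), which holds
uniformly over our family of boxes, would make the distance from $y$ to
the orbit $q^{-1}(o'')$ arbitrarily small as $t$ grows, whereas this
distance is a fixed positive number. Therefore $\lambda\setminus\{o'\}$
crosses a stable side of $P_1$. Let $H_1\in\cH(B_1)$ be the corresponding
half-plane. It contains $o$, and by~\eqref{e:separate} its closure misses
$\del H$. Since $\overline{H_1}$ is connected and $o\in H$, we obtain
$\overline{H_1}\subset H$. This proves $(*)$.

The same $t$, $B_1$ and $H_1$ serve for all points of $B'$ near $x$. So,
for each pair $(B,H)$, finitely many compact sets cover $B'$, on each of
which a single choice works. We make these choices equivariantly, so that
they are finite in number modulo $\pi_1(Y)$. As $\ep\to0$, the
$\ep$--orbits converge to the true orbits with the same initial points,
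uniformly on bounded time intervals, by the Arzel\`a--Ascoli theorem and
unique integrability. Hence there is $\ep>0$ such that $(*)$ remains true
with $\phi_t(x)$ replaced by $\ga(t)$, for every $\ep$--orbit $\ga$ in
$\widetilde Y$ with $\ga(0)=x$.

Suppose that some closed $\ep$--orbit is contractible. It lifts to a
periodic $\ep$--orbit $\ga\colon\R\to\widetilde Y$. Applying $(*)$
repeatedly along $\ga$, we find boxes $B_k$ which meet the image of $\ga$,
and half-planes $H_k\in\cH(B_k)$ with $\overline{H_{k+1}}\subset H_k$ for
all $k\ge0$. These half-planes are pairwise distinct. But the image of
$\ga$ is compact, so it meets only finitely many boxes: a contradiction.
\end{proof}

\end{document}
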